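\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\EM}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Dimensional asymptotics of heat traces on flat tori,\\
and lattices below the Siegel mean at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the heat traces of flat tori of volume one, or equivalently the theta functions $\theta_L$ of lattices of covolume one, as the dimension $n$ grows. The mean of $\theta_L(t)$ over all lattices is $1+t^{-n/2}$, so each single $t$ admits a lattice that does better than the mean. A universally optimal lattice would have to do so for all $t$ at once. We prove that in every sufficiently large dimension some lattice does, i.e.
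\[
\theta_L(t)<1+t^{-n/2}\quad\text{for all } t>0 .
\]
Such a lattice has energy below the mean for every integrable completely monotone potential, at every density. Almost no lattice has this property, but almost every lattice acquires it after a deformation of size $n^{-2/3}$.

The proof rests on a term by term analysis of Rogers' series in large dimension, which remains valid for balls of exponentially large volume.
\end{abstract}

\section{Introduction}

The search for the flat torus with the smallest heat trace, zeta function or height is an old part of the geometry of numbers (see \cite{SaSt} for its history). A lattice that minimizes the theta function at all values of the parameter is known to exist in dimensions $2$, $4$, $8$ and $24$ (\cite{Mon}, \cite{LW}, \cite{CKMRV}). In large dimension there is no candidate, and the natural benchmark is Siegel's mean value \cite{Si}. Cohn and de Courcy-Ireland \cite{CdCI} showed that, for a range of Gaussians, this mean is the minimal energy to leading order.

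Sarnak and Str\"ombergsson \cite{SaSt} turned the mean into a test: a lattice that is optimal for all parameters must beat the mean for all parameters. For the Epstein zeta function the test is negativity on $(0,n/2)$, and they asked whether it can be passed in large dimension. S\"odergren \cite{So} proved that a random lattice passes it on $[(\frac14+\eps)n,\frac n2)$ with positive limiting probability, and on the whole interval with probability tending to zero. The subject of this paper is the same test for the theta function. It is the strongest form of the test, since the inequalities for Riesz potentials, and for all other completely monotone potentials, are integrals of it. We know of no earlier result that gives it in infinitely many dimensions.

In Section \ref{sec:flat} we state the theorem and estimate lattice sums in large dimension. The plan resembles that of M\o ller's work on sphere determinants \cite{Mo}. There an exact series is brought by a functional equation into a form where it can be bounded term by term, with exponential decay in the dimension. Where large terms cancel, another representation is used, in which the cancellation is visible. Our series is Rogers' mean value formula \cite{Ro}, and our functional equation is Poisson summation. Absolute values cannot be taken throughout: for balls of exponentially large volume the high moments diverge, as Str\"ombergsson and S\"odergren found \cite{StSo1}. We remove the divergence by changing the test function on the Fourier side. A theorem on matroids then decides, for each term, which variables to Fourier transform before estimating.

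In Section \ref{sec:deformed} we deform a random lattice so that its vectors, and those of its dual, move outwards on average at every relevant length. The idea of improving a random lattice through the roughly $n^2/2$ parameters of a quadratic form comes from Klartag's work on sphere packings \cite{Kl}. There polynomially many vectors have to be controlled. Here exponentially many contribute, and the deformation depends on all of them, so we need bounds for the Taylor terms of all orders that are uniform in the deformation. We get these by the familiar device of viewing a random tensor as a matrix. Section \ref{sec:rescaled} gives the consequences for energies and zeta functions, and Section \ref{sec:proof} proves the moment lemma.

\section{Flat torus heat traces}
\label{sec:flat}

Let $X_n$ be the space of lattices of covolume one in $\RM^n$, with its invariant probability measure. Passing to the dual lattice, $L\mapsto L^*$, preserves this measure.

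\begin{definition}
For $L\in X_n$ and $t>0$,
\[
\theta_L(t):=\sum_{v\in L}e^{-\pi t|v|^2},\qquad R_L(t):=\theta_L(t)-1-t^{-n/2}.
\]
\end{definition}

Thus $\theta_L(4\pi\tau)$ is the heat trace of $\RM^n/L^*$ at time $\tau$. Siegel's formula gives $\EM R_L(t)=0$, and Poisson summation gives
\begin{equation}\label{FE}
R_L(t)=t^{-n/2}R_{L^*}(1/t).
\end{equation}

\begin{theorem}\label{main}
For every sufficiently large $n$ there is a lattice $L'\in X_n$ with
\begin{equation}\label{goal}
\theta_{L'}(t)<1+t^{-n/2}\quad\text{for all } t>0.
\end{equation}
More precisely, for all $L\in X_n$ outside a set of measure $o(1)$, there is a traceless symmetric matrix $A$, of Hilbert--Schmidt norm at most $n^{-2/3}$, such that $L'=e^AL$ satisfies \eqref{goal}, and
\begin{equation}\label{margin}
R_{L'}(t)\le -c\,n^{1/20}(2t)^{-n/4}\quad\text{for}\quad \tfrac34\le t\le\tfrac43 .
\end{equation}
Here $c>0$ is an absolute constant.
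\end{theorem}

\begin{remark}
The standard deviation of $R_L(t)$ is asymptotic to $\sqrt2\,(2t)^{-n/4}$. So \eqref{margin} is a gain of a power of $n$ over the typical fluctuation. The measure of the set of lattices satisfying \eqref{goal} tends to zero, by \cite{So} and Corollary \ref{zeta} below.
\end{remark}

The proof occupies this section and the next. Throughout, $n$ is large, and $c,C$ are positive constants independent of $n$, as are the constants implied by $\lesssim$. An event is \emph{likely} if its probability tends to $1$. We fix a small $\eps>0$; the constants in exponents $O(\eps)$ are absolute. We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_q$ for $L^q(\RM^n)$ norms.

For $x\in\RM^n$ let $V=V(x)$ be the volume of the ball of radius $|x|$. Put
\[
u=\log V,\qquad y=V^{2/n},\qquad \bar x=x/|x|,\qquad \phi(x)=\bar x\bar x^T-I/n .
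\]
Then $\pi|x|^2=\kappa y$, where $\kappa=\Gamma(\frac n2+1)^{2/n}$ satisfies $\kappa\ge n/(2e)$ and $\kappa\sim n/(2e)$. Radial functions are integrated against $dV=e^udu$. We set
\[
V_1=1.4^{\,n/2},\qquad U=\log V_1 .
\]
A function $F$ from $\RM^n$ to a Euclidean space is called \emph{equivariant} if it is even and intertwines the action of $O(n)$ with an orthogonal representation. Then $\wh F(\xi)=\int F(x)e^{-2\pi i x\cdot\xi}dx$ is real and equivariant, and $|F|$ and $|\wh F|$ are radial. We write
\[
S_L(F):=\sum_{v\in L\setminus\{0\}}F(v)-\int_{\RM^n}F .
\]

We first recall Rogers' formula, in a form suited to centred sums. For $r<n$, the mean of a sum over linearly independent $r$-tuples in $L$ is the integral over $(\RM^n)^r$ (\cite{Si}, \cite{Ro}, \cite{Sch}). An arbitrary $k$-tuple in $L$, of rank $r$, determines a primitive sublattice $M\subset\ZM^k$ of rank $r$. If the rows of the matrix $(b_1,\dots,b_k)$ are a basis of $M$, the tuple is $(xb_1,\dots,xb_k)$ for a unique independent $r$-tuple $x$ in $L$. For a multilinear form $\Lambda$ put
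\[
I_M=\int_{(\RM^n)^r}\Lambda\big(F_1(xb_1),\dots,F_k(xb_k)\big)\,dx .
\]
If $b_i=0$, the $i$th argument splits off as $F_i(0)$. If $M$ contains the $i$th coordinate vector, it splits off as $\int F_i$. Inclusion--exclusion therefore gives
\begin{equation}\label{Rogers}
\EM\,\Lambda\big(S_L(F_1),\dots,S_L(F_k)\big)=\sum_{M\in\mathcal M_k}I_M ,
\end{equation}
where $\mathcal M_k$ consists of the $M$ with no zero column and containing no coordinate vector.

For $k=2$ these are the $\ZM(a,b)$ with $a,b$ coprime and non-zero. By Cauchy--Schwarz, for even $F$ and $G$,
\begin{equation}\label{second}
\EM\langle S_L(F),S_L(G)\rangle=2\int\langle F,G\rangle+O\big(2^{-n/2}\|F\|_2\|G\|_2\big).
\end{equation}
So $S_L$ extends continuously to even $L^2$ functions, and Poisson summation extends with it:
\begin{equation}\label{Poisson}
S_{L^*}(F)=S_L(\wh F)\quad\text{for almost every } L.
\end{equation}

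\begin{lemma}\label{uncertainty}
Let $y_1,y_2\ge1$ and $y_1y_2\le1.7$. If $F$ is supported in $\{y\le y_1\}$, then
\[
\|\one_{y\le y_2}\wh F\|_2\le e^{-cn}\|F\|_2 .
\]
\end{lemma}

\begin{proof}
On each space of spherical harmonics, the Fourier transform is a unimodular multiple of the operator on $L^2(0,\infty)$ with kernel $2\pi\sqrt{r\rho}\,J_\nu(2\pi r\rho)$, for some $\nu\ge\frac n2-1$ (\cite[Ch.~IV, Thm.~3.10]{SW}). In our range $2\pi r\rho\le2\kappa\sqrt{1.7}\le0.97\nu$. By \cite[10.14.5]{DLMF},
\[
|J_\nu(\nu s)|\le\bigg(\frac{s\,e^{\sqrt{1-s^2}}}{1+\sqrt{1-s^2}}\bigg)^{\nu},\qquad 0<s\le1,
\]
and the base increases strictly to $1$. So the truncated kernel has exponentially small Hilbert--Schmidt norm, uniformly in $\nu$.
\end{proof}

The next lemma is the main tool. It is proved in Section \ref{sec:proof}. Let
\[
\mathcal S=\{x: n^{0.99}\le|x|^2\le n^{1.01}\}.
\]

\begin{lemma}[Moment lemma]\label{moments}
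Fix $k$ and $C_0$. Let $F_1,\dots,F_k$ be equivariant, with
\[
\|F_i\|_2,\ \|F_i\|_\infty\le2,\qquad \|F_i\|_1\le n^{C_0n},\qquad
\|\wh F_i\|_\infty\le\gamma,\qquad \|\one_{\RM^n\setminus\mathcal S}F_i\|_2\le\gamma,
\]
and let $|\Lambda(\xi_1,\dots,\xi_k)|\le\prod|\xi_i|$. Then the moment \eqref{Rogers} equals
\begin{equation}\label{partitions}
\sum_{\sigma}2^{k-|\sigma|}\int_{(\RM^n)^{|\sigma|}}\Lambda\big(F_1(x_{\sigma(1)}),\dots,F_k(x_{\sigma(k)})\big)\,dx
+O\big(n^C(\gamma+e^{-\sqrt n})\big).
\end{equation}
The sum is over partitions $\sigma$ of $\{1,\dots,k\}$ without singletons, $|\sigma|$ is the number of blocks, and $\sigma(i)$ is the block of $i$. The constants depend only on $k$ and $C_0$.
\end{lemma}

\begin{remark}\label{model}
The sum in \eqref{partitions} is the corresponding moment of the variables $2\sum_{x\in\mathcal N}F_i(x)-\int F_i$, where $\mathcal N$ is a Poisson process of intensity $\frac12dx$. We call this the Poisson model.
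\end{remark}

The hypothesis on $\wh F_i$ fails for the functions we need, but only on a ball that carries almost none of their $L^2$ norm. Let $r_0$ be the radius of the ball of volume one, and let $\eps_0>0$ be a small constant. Let $B$ and $B'$ be the centred balls of radii $(1+2\eps_0)r_0$ and $\eps_0r_0$, and put
\[
m=\frac{\one_B*\one_{B'}}{\operatorname{vol}B'},\qquad \wt F=F-(m\wh F)^\vee .
\]

\begin{lemma}\label{regular}
Let $F$ be equivariant and supported in $\{1\le V\le V_1\}$, with $\|F\|_2,\|F\|_\infty\le1$. Then
\[
\|F-\wt F\|_2+\|F-\wt F\|_\infty+\|(1-m)\wh F\|_\infty\lesssim e^{-cn},\qquad\|\wt F\|_1\le C^n .
\]
In particular Lemma \ref{moments} applies to $\wt F$, with $\gamma\lesssim e^{-cn}$.
\end{lemma}

\begin{proof}
We have $0\le m\le1$, with $m=1$ for $|\xi|\le(1+\eps_0)r_0$ and $m=0$ for $|\xi|\ge(1+3\eps_0)r_0$. Lemma \ref{uncertainty}, with $y_1=1.4$ and $y_2=1.2$, gives $\|m\wh F\|_2\le e^{-cn}$. Hence $\|m\wh F\|_1\le(1+3\eps_0)^{n/2}e^{-cn}$, which is exponentially small if $\eps_0$ is small enough. This bounds $F-\wt F$ in both norms.

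By Cauchy--Schwarz, $\|m^\vee\|_1\le(\operatorname{vol}B/\operatorname{vol}B')^{1/2}\le C^n$ and $\|F\|_1\le V_1^{1/2}$. This bounds $\|\wt F\|_1$.

Finally we use Strauss's argument for radial functions. The sphere of radius $\rho$ has area $nV/\rho$, which increases with $\rho$. Integrating the derivative of $|\wh F|^2$ from infinity, we get for $|\xi|\ge(1+\eps_0)r_0$
\[
|\wh F(\xi)|^2\le\frac{(1+\eps_0)r_0}{n(1+\eps_0)^n}\cdot2\|\wh F\|_2\|\nabla\wh F\|_2\lesssim(1+\eps_0)^{-n},
\]
since $r_0$ and $\|\nabla\wh F\|_2$ are $O(\sqrt n)$.
\end{proof}

Call a family of radial functions $f_t$, with $t$ in a subinterval of $[1,3]$, \emph{admissible on $[V_-,V_1]$} if $V_-\ge1$, each $f_t$ is supported in $\{V_-\le V\le V_1\}$, the family is Lipschitz in $t$, and
\[
|f_t|\le V^{-1/2},\qquad|\partial_tf_t|\lesssim n|f_t| .
\]
Uniformity in $t$ will come from the following inequality, valid for a Lipschitz path $T_t$ in a normed space and any $t_0$:
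\begin{equation}\label{sup}
\sup_t\|T_t\|^q\le\|T_{t_0}\|^q+q\int\|T_t\|^{q-1}\|\partial_tT_t\|\,dt .
\end{equation}

\begin{proposition}\label{opnorm}
Let $\alpha$ and $\beta$ map the unit sphere to the unit spheres of $\RM^D$ and $\RM^{D'}$, with $D\le D'$. Suppose that $\alpha\beta^T$ is equivariant, and that $\alpha\alpha^T$ and $\beta\beta^T$ have spherical means $I/D$ and $I/D'$. Let $f_t$ be admissible on $[V_-,V_1]$, with $\|f_t\|_2\le b$. Then, with probability at least $1-n^{-2}$,
\[
\sup_t\big\|S_L(f_t\,\alpha\beta^T)\big\|\le n^\eps\Big(bD^{-1/2+\eps}+V_-^{-1/2+\eps}+e^{-n^{0.4}}\Big).
\]
The required size of $n$ does not depend on $D$ or $D'$.
\end{proposition}

\begin{proof}
Fix a multiple $q$ of $4$ with $q\ge\max(8,4/\eps)$. Let $\|\cdot\|_{(q)}$ be the Schatten norm, and let $F=f_t\alpha\beta^T$. The form $\tr(Y_1Y_2^T\cdots Y_{q-1}Y_q^T)$ is bounded by $\prod|Y_i|$. Apply Lemmas \ref{moments} and \ref{regular} to $F/\sqrt n$. They show that $\EM\|S_L(\wt F)\|_{(q)}^q$ differs by $O(n^Ce^{-\sqrt n})$ from the same moment for $F$ in the Poisson model.

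The matrix Rosenthal inequality (\cite[Cor.~7.4]{MJ}, applied to Hermitian dilations) states that independent centred random matrices satisfy
\[
\EM\Big\|\sum Y_j\Big\|_{(q)}^q\le C_q\bigg(\Big\|\Big(\sum\EM Y_jY_j^T\Big)^{\frac12}\Big\|_{(q)}^q+\Big\|\Big(\sum\EM Y_j^TY_j\Big)^{\frac12}\Big\|_{(q)}^q+\sum\EM\|Y_j\|_{(q)}^q\bigg).
\]
Split $\mathcal N$ into $N$ independent processes of equal intensity, and let $N\to\infty$. We have $\int FF^T=\|f_t\|_2^2I/D$, $\int F^TF=\|f_t\|_2^2I/D'$ and $\int|f_t|^q\lesssim V_-^{1-q/2}$. Hence
\[
\EM\|S_L(\wt F)\|^q\lesssim\big(bD^{-1/2+1/q}+V_-^{-1/2+1/q}+e^{-n^{0.45}}\big)^q .
\]
The same bound holds with $n^{-1}\partial_tf_t$ in place of $f_t$. By \eqref{sup} and H\"older's inequality, taking the supremum over $t$ inside the expectation costs a factor $O(n)$. Markov's inequality now gives the claim for $\wt F$. By \eqref{second} and \eqref{sup}, the mean of $\sup_t|S_L(F-\wt F)|^2$ is exponentially small, and the claim for $F$ follows.
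\end{proof}

The deformation will be built from one matrix-valued function. Choose a smooth $\eta:\RM\to[0,1]$, supported in $[n^{1/3},U]$ and equal to $1$ on $[n^{1/3}+1,U-1]$, with each derivative bounded independently of $n$. Put
\begin{equation}\label{Hdef}
H=n^{-1/5}\eta(u)V^{-1/2}\phi .
\end{equation}
Then $\|H\|_2\lesssim n^{0.3}$ and $\|H\|_\infty\le\exp(-\frac12n^{1/3})$.

\begin{proposition}\label{gram}
Let $f_t$ be admissible, with $\|f_t\|_2\lesssim n^{1/4}$, and let $F_t=f_t\phi$. It is likely that, for all $t$,
\begin{align*}
\langle S_L(F_t),S_L(H)\rangle&=2\int\langle F_t,H\rangle+O(n^{0.1}),\\
\langle S_L(F_t),S_{L^*}(H)\rangle&=2\int\langle F_t,\wh H\rangle+O(n^{0.1}).
\end{align*}
\end{proposition}

\begin{proof}
By \eqref{Poisson}, both left sides have the form $\langle S_L(F_t),S_L(G)\rangle$, with $G=H$ or $G=\wh H$. In the first case let $G_1=\wt H$. In the second let
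\[
G_1=(1-m)\,e^{-n^{-20}|\xi|^2}\wh H .
\]
We check the hypotheses of Lemma \ref{moments} in the second case. The Laplacian acts on $|x|^{-2j}\psi(u)V^{-1/2}\phi$ as $|x|^{-2}$ times a second order operator on $\psi$, with constant coefficients of size $O_j(n^2)$. Since $|x|^2\asymp n$ on the support of $H$, we get $\|\Delta^jH\|_2\le C_jn^{j+1}$ for each $j$. So the $L^2$ norm of $G_1$ outside $\mathcal S$ is smaller than any power of $n$, and $\|G-G_1\|_2\lesssim n^{-18}$. Cauchy--Schwarz gives $\|G_1\|_1\le n^{6n}$, and Lemma \ref{regular} bounds $\|G_1\|_\infty$. Finally, $\wh{G_1}$ is $\wt H$ convolved with a probability density.

In both cases, then, $\gamma$ and $\|G_1\|_\infty$ are smaller than any power of $n$. Also $\wt F_t$ and $G_1$ are radial multiples of $\phi$, since $|x|^2\phi$ is harmonic. Put
\[
X_t=\langle S_L(\wt F_t),S_L(G_1)\rangle-2\int\langle\wt F_t,G_1\rangle .
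\]
We compute $\EM X_t^2$ from \eqref{second} and Lemma \ref{moments} with $k=4$, after dividing the functions by $\sqrt n$. One of the three pairings is cancelled by the centring. The other two contain the spherical mean of
\[
\langle\phi(x),\phi(x')\rangle^2=\big((\bar x\cdot\bar x')^2-1/n\big)^2,
\]
which is $O(n^{-2})$. The partition with one block contains the factor $\|G_1\|_\infty^2$. Hence
\[
\EM X_t^2\lesssim n^{-2}\cdot n^{1/2}\cdot n^{0.6}=n^{-0.9}.
\]
In the same way $\EM(\partial_tX_t)^2\lesssim n^{1.1}$, so \eqref{sup} gives $\EM\sup_tX_t^2\lesssim n^{0.1}$. It is therefore likely that $\sup_t|X_t|\le n^{0.1}$. By \eqref{second} and \eqref{sup}, the error made in returning to $F_t$ and $G$ has a supremum of mean $o(1)$.
\end{proof}

\section{Deformed torus heat traces}
\label{sec:deformed}

We fix the parameters
\[
p=\sqrt{\log n},\qquad V_*=n^{0.48},\qquad V_0=n^{0.8},\qquad K=n^{0.3+\eps}.
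\]
Let $\Sigma(L)$ be the set of non-zero $v\in L$ with $V(v)\le V_*$. Define traceless symmetric matrices by
\[
P(L)=p\sum_{v\in\Sigma(L)}\phi(v)+S_L(H),\qquad P=P(L)-P(L^*),
\]
and put $g=e^{P/n}$ and $L'=gL$. The first term of $P(L)$ lengthens each of the shortest vectors. The second gives the long vectors a small outward bias.

Replacing $L$ by $L^*$ changes the sign of $P$, and so replaces $L'$ by its dual. By \eqref{FE}, it is enough to prove that the inequalities of Theorem \ref{main} are likely to hold for $t\ge1$.

Write
\[
|gx|^2=|x|^2\Big(1+\frac{2\delta(x)}n\Big),\qquad\delta(x)=\bar x^TQ\bar x,\qquad Q=\frac n2\big(e^{2P/n}-I\big),
\]
and let $\delta_-=\max(-\delta,0)$.

\begin{proposition}\label{basic}
The following statements are likely.
\begin{itemize}
\item[(i)] For every $W\le V_0$, each of $L$ and $L^*$ has at most $e^{p/4}W$ non-zero vectors with $V\le W$.
\item[(ii)] $|P|,|Q|\le K$, $\ \|Q\|\lesssim p$, $\ |Q-P|\le n^{-1/2}$ and $\ 0\le\tr Q\le1$.
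\item[(iii)] $\delta(v)\ge p$ for $v\in\Sigma(L)$, and
\[
\sum_{v\in L,\ V_*<V(v)\le V_0}V(v)^{-1/2}\,\delta_-(v)\le n^{0.2+O(\eps)}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
By Siegel's formula, it is likely that there is no non-zero vector with $V\le e^{-p/8}$. Markov's inequality, at $O(\log n)$ dyadic values of $W$, then gives (i).

Next we show that short vectors are almost orthogonal. Rogers' formula for pairs gives
\[
\EM\sum_{v,v'\in\Sigma(L),\ v'\ne\pm v}(\bar v\cdot\bar v')^2\lesssim V_*^2/n=n^{-0.04}.
\]
For $v\in L$ put $\omega(v)=\sum_{w\in\Sigma(L^*)}(\bar v\cdot\bar w)^2$. Let $W$ be $V_*$ or $V_0$, and let $N$ count the non-zero $v\in L$ with $V\le W$. Since $\phi$ has spherical mean zero,
\[
\sum_{v\in L,\ 0<V(v)\le W}\omega(v)=\big\langle S_L(\one_{V\le W}\phi),S_{L^*}(\one_{V\le V_*}\phi)\big\rangle+\frac{N\cdot\#\Sigma(L^*)}n .
\]
The first term has exponentially small mean, by \eqref{second}, \eqref{Poisson} and Lemma \ref{uncertainty}. The second has mean $O(WV_*/n)$, by Cauchy--Schwarz and \eqref{second}. So three things are likely:
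\begin{itemize}
\item the unit vectors of $\Sigma(L)$, taken up to sign, have Gram matrix $I+o(1)$ in Hilbert--Schmidt norm, and so do those of $\Sigma(L^*)$;
\item $\omega(v)=o(1)$ on $\Sigma(L)$;
\item $\sum_{V(v)\le V_0}\omega(v)\le n^{0.28+\eps}$.
\end{itemize}

It follows that the first term of $P(L)$ has operator norm $O(p)$ and Hilbert--Schmidt norm at most $n^{1/4}$. For the second term, $|S_L(H)|=o(K)$ is likely by \eqref{second}. Proposition \ref{opnorm}, with $\alpha=\beta=\bar x$, gives $\|S_L(H)\|\le n^{-0.2+O(\eps)}$; removing the trace at most doubles the operator norm. The same bounds hold for $L^*$. Now (ii) follows by expanding the exponential and using $\tr P=0$.

For $v\in L$ we obtain
\[
\delta(v)\ge2p\,\one_{\Sigma(L)}(v)-p\,\omega(v)-n^{-0.2+O(\eps)} .
\]
This gives the first part of (iii). By (i), the sum in the second part is at most
\[
pV_*^{-1/2}n^{0.28+\eps}+n^{-0.2+O(\eps)}V_0^{1/2}\le n^{0.2+O(\eps)} .\qedhere
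\]
\end{proof}

We now describe the Gaussians in the variable $u$. Let $t_1=n/(2\kappa)$, so that $t_1\le e$ and $t_1\to e$. For $1\le t\le t_1$ put
\[
f_t=Z_t^{-1}e^{-\pi t|x|^2},\qquad w_t=V^{1/2}f_t,\qquad z=\frac{2\pi t|x|^2}n=\frac{ty}{t_1},
\]
where $Z_t$ is chosen so that the maximum of $w_t$ over $u\ge u_*:=\log V_*$ is $1$. Since $\det g=1$,
\begin{equation}\label{exact}
R_{L'}(t)=Z_t\,S_L(f_t\circ g),\qquad f_t\circ g=f_t\,e^{-z\delta}.
\end{equation}
The two quantities that measure our gain are
\[
a_t=\int_{V\le V_*}f_t\,dx,\qquad\ell_t=\int_{u_*}^Uw_t\,du .
\]

As a function of $u$, we have $(\log w_t)'=\frac12-z$ and $(\log w_t)''=-2z/n$. Also $1/e\le z\le1.4$ for $1\le V\le V_1$. So $w_t$ is log-concave, and comparable to a Gaussian of width $\sqrt n$ near its critical point $y=t_1/(2t)\le e/2<1.4$. We draw the following conclusions.
\begin{itemize}
\item[(a)] $\|\one_{V_*<V\le V_1}f_t\|_2^2\le\ell_t\lesssim\sqrt n$.
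\item[(b)] Either the critical point lies to the right of $u_*$, and $\ell_t\gtrsim\sqrt n$, or $w_t(u_*)=1$, and $a_t\ge V_*^{1/2}=n^{0.24}$.
\item[(c)] For $u\ge U$ we have $w_t\le e^{-cn-c(u-U)}$. If $t\ge1.2$, then $f_t$ has exponentially small $L^2$ norm on $\{y\ge1.2\}$. If $t\le1.2$, the same holds on $\{V\le V_0\}$.
\item[(d)] For $0\le k\le n$, the family $(z/2)^kf_t$, restricted to any fixed shell within $\{V_*<V\le V_1\}$, is admissible.
\end{itemize}
For (b) we used that $f_t$ decreases with $|x|$, and for (d) that $|\partial_t\log Z_t|\lesssim n$.

We split \eqref{exact} into three ranges of $V$, and treat the two outer ones first.

\begin{proposition}\label{outer}
It is likely that, for all $t\in[1,t_1]$,
\begin{align*}
S_L(\one_{V\le V_0}\,f_t\circ g)&\le-\tfrac12a_t+S_L(\one_{V_*<V\le V_0}f_t)+n^{0.2+O(\eps)},\\
|S_L(\one_{V>V_1}\,f_t\circ g)|&\le1 .
\end{align*}
\end{proposition}

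\begin{proof}
By Proposition \ref{basic}(i) and the monotonicity of $f_t$, we have $\sum_{\Sigma(L)}f_t\le e^{p/4}a_t$. On $\Sigma(L)$ we also have $V\ge e^{-p/4}$, so that $z\ge\frac13$, and $\delta\ge p$. Hence
\[
\sum_{v\in\Sigma(L)}f_t(gv)\le e^{-p/12}a_t .
\]
For $V_*<V\le V_0$ we use
\[
f_t\,(e^{-z\delta}-1)\le2e^{Cp}\,V^{-1/2}\delta_-
\]
and Proposition \ref{basic}(iii). By Jensen's inequality, the mean of $e^{-z\delta}$ over a sphere in $\{V\le V_0\}$ is at least $e^{-z\tr Q/n}\ge1-2/n$. Since $\int_{V_*<V\le V_0}f_t\le2V_0^{1/2}$, the first inequality follows.

For the second, expanding $e^{-z\delta}$ bounds the left side by
\[
\sum_{k\ge0}\frac{K^k}{k!}\,\sup_t\big|S_L(\one_{V>V_1}z^kf_t\,\bar x^{\otimes2k})\big| .
\]
We have $(Kz)^k/k!\le2^{-k}e^{2Kz}$, and differentiation in $t$ produces a factor $O(k+n+|x|^2)$. So by \eqref{second} and \eqref{sup}, the mean of this series is at most
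\[
C\sup_t\big\|\one_{V>V_1}(n+|x|^2)e^{2Kz}f_t\big\|_2 .
\]
This is exponentially small: at $u=U$ we use (c) and $K=o(n)$, and for $u\ge U$ we have $z\ge1.4/e>\frac12$, so the profile still decays exponentially in $u$.
\end{proof}

The middle range is $\mathcal R=\{V_0<V\le V_1\}$. There the deformation is not small enough for a Taylor expansion of fixed order, and we let the order grow with $V$.

\begin{proposition}\label{middle}
It is likely that, for all $t\in[1,t_1]$,
\[
S_L(\one_{\mathcal R}\,f_t\circ g)\le S_L(\one_{\mathcal R}f_t)-\tfrac12n^{-1/5}\big(\ell_t-n^{1/3}-2\big)_++n^{0.23+O(\eps)} .
\]
\end{proposition}

\begin{proof}
Let $\mathcal R_2=\mathcal R\cap\{V<n^3\}$, and for even $k\ge4$ let
\[
\mathcal R_k=\mathcal R\cap\{n^{k-1}\le V<n^{k+1}\}.
\]
These sets are empty for $k>n/2$. For any $k\ge0$, let $\mathcal R_{>k}$ be the union of the $\mathcal R_j$ with $j>k$. On $\mathcal R_k$ we expand $e^{-z\delta}$ to order $k-1$. Since $|\delta|\lesssim p$ and $k$ is even, the remainder is at most $n^\eps(z\delta)^k/k!$. Therefore
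\begin{equation}\label{Taylor}
\begin{split}
S_L(\one_{\mathcal R}\,f_t\circ g)\le{}&\sum_{k\ge0}\frac{(-1)^k}{k!}S_L(\one_{\mathcal R_{>k}}f_tz^k\delta^k)\\
&+n^\eps\sum_{k\ge2\ \mathrm{even}}\frac1{k!}\Big(S_L(\one_{\mathcal R_k}f_tz^k\delta^k)+2\int_{\mathcal R_k}f_tz^k\delta^k\Big).
\end{split}
\end{equation}
The term $k=0$ is $S_L(\one_{\mathcal R}f_t)$.

\smallskip
\emph{The terms with $k\ge2$.} For a standard Gaussian vector $G$ and $s\ge2$, hypercontractivity gives $(\EM|G^TQG|^s)^{1/s}\le\tr Q+Cs|Q|$ (\cite[Thm.~5.10]{Ja}). Since $\EM|G|^{2s}\ge n^s$, we get on the unit sphere, with its probability measure,
\begin{equation}\label{hyper}
\|\delta\|_{L^s(S^{n-1})}\le CsK/n .
\end{equation}
Also $\int_{\mathcal R_k}f_t\le2n^{(k+1)/2}$. So the integrals in \eqref{Taylor} contribute at most
\[
n^\eps\sum_{k\ge2}\sqrt n\,\big(CK/\sqrt n\big)^k\le n^{0.1+O(\eps)} .
\]

For the lattice sums we need bounds that are uniform in $Q$. The homogeneous polynomials of degree $2j$, for $1\le j\le n/2$, restrict to a space of functions on the sphere of dimension $D_j=\binom{n+2j-1}{2j}$, and
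\[
(n/2j)^{2j}\le D_j\le\min\big(n^{2j},(en/j)^{2j}\big).
\]
Let $\alpha_j$ be the vector formed by an orthonormal basis of this space, divided by $\sqrt{D_j}$. By rotation invariance $|\alpha_j|=1$, and $\alpha_j\alpha_j^T$ has mean $I/D_j$. We can write $\delta^j=\langle\alpha_j,\xi_j\rangle$, and \eqref{hyper} gives
\[
|\xi_j|=\sqrt{D_j}\,\|\delta^j\|_{L^2(S^{n-1})}\le(CK)^j .
\]
With $i=\lfloor k/2\rfloor$ and $j=k-i$, every radial $f$ thus satisfies
\[
|S_L(f\delta^k)|\le(CK)^k\,\big\|S_L(f\alpha_i\alpha_j^T)\big\| .
\]
The matrix on the right does not involve $Q$.

We apply Proposition \ref{opnorm} to the $O(n)$ families that occur in \eqref{Taylor}. By (a) and (d) we may take $b=Cn^{1/4}$, with $V_-=V_0$ for $k=2$ and $V_-=n^{k-1}$ for $k\ge3$. Since $k^i\le e^kk!$, each lattice sum of order $k$, divided by $k!$, is at most
\[
n^\eps\bigg((CKn^\eps)^k\Big(n^{1/4-\lfloor k/2\rfloor}+V_-^{-1/2}\Big)+\frac{(CK)^k}{k!}e^{-n^{0.4}}\bigg).
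\]
The first of these three terms is largest for $k=3$, where it is $n^{0.15+O(\eps)}$. The second is largest for $k=2$, where it is $n^{0.2+O(\eps)}$. Both decrease geometrically along even and along odd $k$. The third sums to at most $n^\eps e^{CK-n^{0.4}}=o(1)$. So the terms with $k\ge2$ contribute at most $n^{0.2+O(\eps)}$ to \eqref{Taylor}.

\smallskip
\emph{The term $k=1$.} This is $-\langle Q,T_t\rangle$, where $T_t=S_L(\one_{\mathcal R}zf_t\,\bar x\bar x^T)$. Proposition \ref{opnorm}, with $D=n$, gives $\|T_t\|\le n^{-1/4+O(\eps)}$. Hence $|\langle Q-P,T_t\rangle|\le1$. Each $\phi(v)$ has trace norm at most $2$, so the sums over $\Sigma(L)$ and $\Sigma(L^*)$ in $P$ contribute at most
\[
4p\,e^{p/4}V_*\|T_t\|\le n^{0.23+O(\eps)} .
\]
The rest of $P$ is $S_L(H)-S_{L^*}(H)$, which is traceless. Put $F_t=\one_{\mathcal R}zf_t\phi$. By Proposition \ref{gram}, the remaining contribution is
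\[
-2\int\langle F_t,H\rangle+2\int\langle F_t,\wh H\rangle+O(n^{0.1}).
\]
The first integrand has constant sign, and $z\ge1/e$, so
\[
2\int\langle F_t,H\rangle=2\Big(1-\frac1n\Big)n^{-1/5}\int\eta\,z\,w_t\,du\ge\tfrac12n^{-1/5}\big(\ell_t-n^{1/3}-2\big)_+ .
\]

It remains to show that $\int\langle F_t,\wh H\rangle\le o(1)$. If $t\ge1.2$, then by (c) we may restrict $F_t$ to $\{y\le1.2\}$, and Lemma \ref{uncertainty} makes the integral exponentially small. If $t\le1.2$, then by (c) we may instead drop the factor $\one_{\mathcal R}$. The function $zf_t\phi$ is a positive multiple of $|x|^2\phi\,e^{-\pi t|x|^2}$, whose Fourier transform is
\[
-t^{-n/2-2}\,|\xi|^2\phi(\xi)\,e^{-\pi|\xi|^2/t}.
\]
By Parseval's formula and \eqref{Hdef}, the integral is then negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $A=P/n$, so that $|A|\le K/n\le n^{-2/3}$. The family
\[
(1+\ell_t)^{-1/2}\,\one_{V_*<V\le V_1}f_t
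\]
is admissible, with $L^2$ norm at most $1$. By Proposition \ref{opnorm} with $D=D'=1$, it is likely that
\[
|S_L(\one_{V_*<V\le V_1}f_t)|\le3n^\eps(1+\ell_t)^{1/2}
\]
for all $t\in[1,t_1]$. Combining this with \eqref{exact} and Propositions \ref{outer} and \ref{middle}, we get
\begin{equation}\label{final}
\frac{R_{L'}(t)}{Z_t}\le-\frac{a_t}2-\frac{(\ell_t-n^{1/3}-2)_+}{2n^{1/5}}+n^{O(\eps)}\big(n^{0.23}+\ell_t^{1/2}\big).
\end{equation}

If $\ell_t\le n^{0.46}$, then $a_t\ge n^{0.24}$ by (b), while the last term is at most $n^{0.23+O(\eps)}$. If $\ell_t>n^{0.46}$, the second term is below $-\frac14n^{0.26}$, while by (a) the last is at most $n^{0.25+O(\eps)}$. For small $\eps$, the right side of \eqref{final} is negative in both cases. This proves \eqref{goal} for $1\le t\le t_1$.

Next, $V(gv)=V(v)e^{\delta(v)+o(1)}$. By Proposition \ref{basic}, every non-zero $v'\in L'$ therefore has $V(v')\ge1$, that is $\pi|v'|^2\ge\kappa$. So each term of $t^{n/2}(\theta_{L'}(t)-1)$ decreases for $t\ge t_1$, and \eqref{goal} extends to all $t\ge1$.

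Finally let $1\le t\le\frac43$. The critical point of $w_t$ has $y=t_1/(2t)>1.01$, so $\ell_t\asymp\sqrt n$. By Stirling's formula, $Z_t\asymp n^{-1/4}(2t)^{-n/4}$. Now \eqref{final} gives \eqref{margin} in this range. The range $t\le1$ follows from \eqref{FE}, since all these statements are also likely for the dual of $L'$.
\end{proof}

\section{Energies and zeta functions on rescaled tori}
\label{sec:rescaled}

Rescaling a lattice only changes $t$. So the single inequality \eqref{goal} covers all densities, and by integration it covers all mixtures of Gaussians. By Bernstein's theorem, the completely monotone functions that vanish at infinity are exactly these mixtures.

\begin{corollary}
For every sufficiently large $n$ there is a lattice $L\in X_n$ such that
\[
\sum_{v\in\lambda L\setminus\{0\}}f(|v|^2)<\lambda^{-n}\int_{\RM^n}f(|x|^2)\,dx
\]
for every $\lambda>0$, and every completely monotone $f\not\equiv0$ for which the integral is finite.
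\end{corollary}

\begin{proof}
Write $f(r)=\int_0^\infty e^{-\pi tr}d\mu(t)$ with $\mu\ge0$. The left side minus the right side is $\int R_L(\lambda^2t)\,d\mu(t)<0$.
\end{proof}

The same argument applies to zeta functions, also beyond their range of convergence. For $\mu>0$ let $\zeta_\mu(s)$ be the spectral zeta function of $\Delta+\mu^2$ on $\RM^n/L^*$. Let $E(L,s)$ be the continuation of $\sum_{v\ne0}|v|^{-2s}$.

\begin{corollary}\label{zeta}
If $L$ satisfies \eqref{goal}, then for all $\mu>0$ and $s>0$,
\[
\zeta_\mu(s)-\frac{\Gamma(s-\frac n2)}{(4\pi)^{n/2}\Gamma(s)}\,\mu^{n-2s}<\mu^{-2s},
\]
the poles on the left being removable. In the massless case, $E(L,s)<0$ for $0<s<n/2$, which is the property considered in \cite{SaSt} and \cite{So}.
\end{corollary}

\begin{proof}
By \eqref{FE}, $R_L$ is bounded near $0$, and it is $O(t^{-n/2})$ at infinity. By analytic continuation from $s>n/2$, the left side minus the right side equals
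\[
\frac1{\Gamma(s)}\int_0^\infty R_L(4\pi\tau)\,e^{-\mu^2\tau}\tau^{s-1}d\tau<0 .
\]
Similarly, Riemann's splitting of the theta integral at $t=1$ gives
\[
\pi^{-s}\Gamma(s)E(L,s)=\int_0^\infty R_L(t)\,t^{s-1}dt\qquad\text{for }0<s<n/2.\qedhere
\]
\end{proof}

\begin{remark}
We have not computed the dimension from which Theorem \ref{main} applies, and we do not know whether \eqref{goal} can be achieved in every dimension. The theorem does not produce a universally optimal lattice. It shows that no comparison of Gaussian energies with their Siegel means can exclude one in large dimension.
\end{remark}

\section{Proof of a moment lemma}
\label{sec:proof}

\begin{proof}[Proof of Lemma \ref{moments}]
We estimate \eqref{Rogers} term by term. Let $M\in\mathcal M_k$ have rank $r$, and let $E=\{1,\dots,k\}$. A \emph{basis} is a set $B\subset E$ of $r$ independent columns, and $d_B$ is the absolute value of its minor, a positive integer.

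\smallskip
\emph{Large minors.} Taking the columns in $B$ as variables gives
\[
|I_M|\le d_B^{-n}\prod_{i\in B}\|F_i\|_1\prod_{i\notin B}\|F_i\|_\infty\lesssim d_B^{-n}\,n^{C_0kn}.
\]
The signed minors determine $M$, so at most $CT^{2^k}$ lattices have all $d_B\le T$. Hence \eqref{Rogers} converges absolutely, and the $M$ with some $d_B\ge n^{C_0k+1}$ contribute $O(n^{C-n})$ in total.

There remain at most $n^C$ lattices. We show that each of them either occurs in \eqref{partitions} or has $I_M=O(\gamma+e^{-\sqrt n})$. We use repeatedly that, if an integer matrix has disjoint bases $B_1$ and $B_2$, then by Cauchy--Schwarz
\begin{equation}\label{CS}
\int\prod_i|F_i(xb_i)|\,dx\le(d_{B_1}d_{B_2})^{-n/2}\prod_{i\in B_1\cup B_2}\|F_i\|_2\prod_{i\notin B_1\cup B_2}\|F_i\|_\infty .
\end{equation}

\smallskip
\emph{Case 1: $M$ has no two disjoint bases.} Here we need cancellation. The matroid union theorem (\cite[\S11.3]{Ox}) states that
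\[
\max_{B_1,B_2}|B_1\cup B_2|=\min_{J\subset E}\big(|E\setminus J|+2\rk J\big),
\]
where $\rk J$ is the rank of the columns in $J$. Choose $B_1$, $B_2$ and $J$ attaining the two sides, and put $J'=E\setminus J$. Equality forces $J'\subset B_1\cup B_2$, and it forces $B_1\cap J$ and $B_2\cap J$ to be disjoint bases for the columns in $J$. In particular the non-empty set $B_1\cap B_2$ lies in $J'$.

Let $M_0\subset\ZM^{J'}$ be the primitive sublattice formed by the elements of $M$ that vanish on $J$. Then $B_1\cap J'$ and $B_2\cap J'$ are bases for $M_0$. Their complements in $J'$ are bases for the orthogonal lattice $M_0^\perp\subset\ZM^{J'}$. These complements are disjoint, and together they miss exactly $B_1\cap B_2$.

In $I_M$ we integrate first over the cosets of $M_0\otimes\RM^n$, on which the arguments of the $F_i$ with $i\in J$ are constant. By Fourier inversion, this inner integral equals an integral over $M_0^\perp\otimes\RM^n$, with $\wh F_i$ in place of $F_i$ for $i\in J'$, and with an extra factor of modulus one. No constant appears, because $M_0$ and $M_0^\perp$ have equal covolume. By \eqref{CS}, applied to $M_0^\perp$ and the $\wh F_i$, the inner integral is at most
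\[
C\prod_{i\in B_1\cap B_2}\|\wh F_i\|_\infty\prod_{i\in J}|F_i(xb_i)| .
\]
The outer integral is taken over the projection of $M$ to $\ZM^J$, tensored with $\RM^n$. This projection has two disjoint bases, so \eqref{CS} applies again. Thus $I_M=O(\gamma)$.

To justify the inversion, first convolve each $F_i$ with a narrow Gaussian of integral one. This increases none of the norms used. One can then pass to the limit, because every column lies in a basis, so that $I_M$ is continuous in each $F_i$ for the $L^1$ norm.

\smallskip
\emph{Case 2: there are disjoint bases with $d_{B_1}d_{B_2}\ge2$.} Then $I_M=O(2^{-n/2})$ by \eqref{CS}.

\smallskip
\emph{Case 3: there are disjoint bases with $d_{B_1}=d_{B_2}=1$, whose transition matrix $W\in GL_r(\ZM)$ is not a signed permutation.} Let $x=(x_i)$ be the arguments belonging to $B_1$, and let $x'_i=\sum_jW_{ij}x_j$ be those belonging to $B_2$. Let $\mathcal G$ be the set of $r$-tuples of vectors in $\mathcal S$ whose mutual inner products are at most $n^{0.8}$ in absolute value.

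We claim that $x$ and $x'$ cannot both lie in $\mathcal G$. Suppose that they do, and let $\Gamma$ and $\Gamma'=W\Gamma W^T$ be their Gram matrices. Both have their spectrum in $[\frac12n^{0.99},2n^{1.01}]$, so the entries of $W$ and $W^{-1}$ are $O(n^{0.01})$. The identity $W\Gamma=\Gamma'(W^{-1})^T$ then gives
\[
W_{ij}\,|x_j|^2=|x_i'|^2\,(W^{-1})_{ji}+O(n^{0.81}).
\]
So if $W_{ij}\ne0$, then $(W^{-1})_{ji}$ is a non-zero integer of the same sign. Since $\sum_jW_{ij}(W^{-1})_{ji}=1$, each row of $W$ has exactly one non-zero entry, equal to $\pm1$. This contradiction proves the claim.

Two independent uniform unit vectors have inner product above $n^{-0.21}$ in absolute value with probability at most $2\exp(-\frac12n^{0.58})$. Since the $|F_i|$ are radial,
\[
\int_{x\notin\mathcal G}\prod_{i\in B_1}|F_i(x_i)|^2\,dx\lesssim\gamma^2+\exp(-\tfrac12n^{0.58}),
\]
and the same holds for $B_2$ and $x'$. Apply Cauchy--Schwarz as in \eqref{CS}, once on $\{x\notin\mathcal G\}$ and once on $\{x'\notin\mathcal G\}$. These two sets cover the domain, so $I_M=O(\gamma+e^{-\sqrt n})$.

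\smallskip
\emph{Case 4: none of the above.} Then there are disjoint bases $B_1$ and $B_2$, and the two members of any such pair differ by a signed permutation. Every column outside $B_1\cup B_2$ is non-zero, so it can be exchanged into $B_2$. Hence every column equals, up to sign, a column of $B_1$, and each column of $B_1$ occurs at least twice. Thus $M$ is a direct sum of lattices $\ZM(\pm1,\dots,\pm1)$, supported on the blocks of a partition $\sigma$ without singletons.

There are $2^{k-|\sigma|}$ such lattices for each $\sigma$. Since the $F_i$ are even, they all give the same integral, and their sum is the main term of \eqref{partitions}.
\end{proof}

\end{document}
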